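\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}

\begin{document}

\title{Ping-pong along the highest root over a local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every lattice in a simple algebraic group of rank $r\geq 2$ over a nonarchimedean local field contains an undistorted copy of $\Z^r*\Z$. The rank $r$ is optimal. Any free abelian subgroup of the lattice can serve as the first free factor after passing to finite index, and in positive characteristic this passage is unnecessary. We also find an undistorted $\Z^r*\Z$ in every lattice of a real or complex simple group of rank $r\geq2$ whose Dynkin diagram has no symmetries. This extends a theorem of Douba, Kubrak, and Tsouvalas on $\SL_3$. The case of $\SL_3(\Z)$ is not resolved.
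\end{abstract}

\maketitle

Let $k$ be a local field, let $\bG$ be a connected absolutely almost simple $k$-group of $k$-rank $r\geq 1$, and write $G=\bG(k)$. We call $g\in G$ a \emph{partner} for a finitely generated subgroup $\Delta<G$ if $g$ has infinite order and the natural map $\Delta*\langle g\rangle\to G$ is injective with quasi-isometrically embedded image. The group $\langle\Delta,g\rangle$ is then undistorted in every finitely generated subgroup of $G$ containing it. For nonarchimedean $k$ of residue characteristic $p$, set $d=[k:\Q_p]$ if $\operatorname{char}k=0$, and $d=\infty$ otherwise. Our main result is the following.

\begin{theorem}\label{thm:main}
Suppose $k$ is nonarchimedean. Let $\Lambda<G$ be a lattice, and let $\Delta'<\Lambda$ be isomorphic to $\Z^m$, where $m\geq 1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Some finite-index subgroup of $\Delta'$ has a partner in $\Lambda$.
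\item If $m<d$, or if $m=r\leq d$, then $\Delta'$ itself has a partner in $\Lambda$. In particular, this is always so when $\operatorname{char}k>0$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:zr}
One always has $m\leq r$ (Lemma~\ref{lem:abelian}), and for $r\geq2$ every lattice $\Lambda$ contains a copy of $\Z^r$. Indeed, $\Lambda$ is arithmetic \cite[Ch.~IX]{Margulis}, \cite{Venky}. Up to commensurability and finite kernels, it is thus the group of $S$-integral points of an absolutely almost simple group $\bH$ over a global field $F$, where $\bH$ has rank $r$ at one place $w\in S$ and is anisotropic at the other places in $S$. By \cite[Thm.~1]{PR}, there is an $F$-anisotropic maximal $F$-torus of $\bH$ in any prescribed conjugacy class of maximal $F_w$-tori. We take one of $F_w$-rank $r$. Its $S$-integral points form a group of rank $r$, by Dirichlet's unit theorem for tori.
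\end{remark}

Every finite free product of free abelian groups of rank at most $r$ is a retract of a finite-index subgroup of $\Z^r*\Z$. We therefore obtain the following.

\begin{corollary}\label{cor:free}
Suppose $k$ is nonarchimedean and $r\geq 2$, and let $\Lambda<G$ be a lattice. Then $\Z^{m_1}*\dots*\Z^{m_j}$ embeds in $\Lambda$ if and only if $m_i\leq r$ for all $i$, and in that case it embeds as an undistorted subgroup. For example, $\SL_n(\mathbb{F}_q[t])$ contains an undistorted $\Z^{n-1}*\Z$ for every $n\geq3$.
\end{corollary}

The method also reaches many archimedean lattices, among them $\mathrm{Sp}_{2n}(\Z)$ and $E_8(\Z)$.

\begin{theorem}\label{thm:real}
Suppose $k$ is $\R$ or $\mathbb{C}$, that $r\geq2$, and that $\bG$ has absolute type $B_n$, $C_n$, $E_7$, $E_8$, $F_4$, or $G_2$. Then every lattice in $G$ contains an undistorted subgroup isomorphic to $\Z^r*\Z$.
\end{theorem}

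The case $\bG=\SL_3$, $m=2$ of Theorem~\ref{thm:main}(i) is the theorem of Douba, Kubrak, and Tsouvalas \cite{DKT}. In that case, part~(ii) removes their passage to finite index for every $k$ other than the fields $\Q_p$. More recently, Tsouvalas \cite{Tsouvalas} embedded the free product of any two discrete subgroups of $\SL_n(k)$ discretely in $\SL_N(k)$, for $k$ nonarchimedean and $N$ much larger than $n$. Here, by contrast, both the ambient group and the lattice are prescribed. Over $\R$, Soifer found discrete copies of $\Z^2*\Z$ in $\SL_3(\R)$ (see the discussion in \cite{DKT}), and Danciger, Gu\'eritaud, and Kassel \cite{DGK} found discrete copies of $\Z^{n-1}*\Z^{n-1}$ in $\SL_n(\R)$.

The arguments of \cite{DKT} and \cite{DGK} produce free products from a flag that is uniformly transverse to the rest of its orbit, and so do ours. From \cite{DKT} we also take the idea of passing to a subgroup whose eigenvalues are close to powers of a fixed high power of a uniformizer. The new ingredients are Lemma~\ref{lem:root}, which supplies the required flags in the flag variety of the highest root, the dimension count behind part~(ii), and the choice of tori in Theorem~\ref{thm:real}. Long roots play a related role in Tomanov's work on generalized identities \cite{Tomanov}.

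We leave two questions open. First, Theorem~\ref{thm:real} omits the types $A_n$, $D_n$, and $E_6$, and so does not decide whether $\SL_3(\Z)$ contains $\Z^2*\Z$ \cite[Prob.~3.3]{Problems}. Work of Dey and Hurtado \cite{DH} rules out our kind of ping-pong there. Second, we do not know whether the numerical hypothesis in Theorem~\ref{thm:main}(ii) is needed in characteristic zero; see Remark~\ref{rem:Qp}.

We now set up notation, referring to \cite[\S\S20--21]{Borel} for the structure theory. Fix $\varpi\in k$ with $|\varpi|>1$; if $k$ is nonarchimedean, we take $\varpi^{-1}$ to be a uniformizer. Let $\bS$ be a maximal $k$-split torus of $\bG$, with cocharacter lattice $Y\cong\Z^r$ and normalizer $N$ in $G$. Let $\bP,\bP^-\supset\bS$ be opposite minimal parabolic $k$-subgroups with unipotent radicals $\bU,\bU^-$. We write $P,P^-,U,U^-$ for their groups of $k$-points. Let $n_0\in N$ represent the longest element of the Weyl group. The root system of $\bG$ relative to $\bS$ is irreducible, though possibly nonreduced. Let $\theta$ be its highest root, let $\ell$ be the dimension of the root space $\mathfrak g_\theta$ in the Lie algebra $\mathfrak g$ of $\bG$, and put
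\[
V=\textstyle\bigwedge^{\ell}\mathfrak g .
\]
We give $V$ the sup norm of a basis of $\bS$-weight vectors. Elements of $G$ are regarded as operators on $V$, and $\|\cdot\|$ also denotes the operator norm.

Every weight of $V$ lies between $-\ell\theta$ and $\ell\theta$ in the dominance order, and the weight spaces of $\ell\theta$ and $-\ell\theta$ are lines. Let $v$ and $\bar v$, respectively, be the basis vectors spanning them. Let $\bar f\in V^*$ be the coordinate along $v$, and $f\in V^*$ the coordinate along $\bar v$. Then $P$ preserves the lines $kv$ and $kf$, the group $P^-$ preserves $k\bar v$ and $k\bar f$, and $n_0$ exchanges $kv$ with $k\bar v$ and $kf$ with $k\bar f$. For $x,y\in G$ and $A\in\End(V)$, set
\[
v_x=xv,\qquad f_x=f\circ x^{-1},\qquad \varphi_A(x,y)=f_x(Av_y).
\]
For $\nu\in Y$, let $M(\nu)$ be the maximum of $\langle\chi,\nu\rangle$ over the weights $\chi$ of $V$. Let $E_\nu$ be the projection onto the sum of the weight spaces where this maximum is attained, along the other weight spaces. The function $M$ extends to a norm on $Y\otimes\R$, and there are only finitely many operators $E_\nu$.

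We call $(x_+,x_-)\in G\times G$ a \emph{limit pair} of a subgroup $\Lambda<G$ if there are $g_j\in\Lambda$ with $[g_j^{\pm1}]\to[v_{x_\pm}\otimes f_{x_\mp}]$ in $\mathbb P(\End(V))$. For a finitely generated $\Delta<G$ with word length $|\cdot|$, and a pair $(x_+,x_-)$, we consider two conditions.
\begin{itemize}
\item[(Q)] There are $a,b>0$ such that $\log\|\gamma\|\geq a|\gamma|-b$ for all $\gamma\in\Delta$.
\item[(T)] We have $\varphi_1(x_+,x_-)\varphi_1(x_-,x_+)\neq0$, and there is $\varepsilon>0$ such that $|\varphi_\gamma(x,y)|\geq\varepsilon\|\gamma\|$ for all $\gamma\in\Delta\smallsetminus\{1\}$ and $x,y\in\{x_+,x_-\}$.
\end{itemize}
By Proposition~\ref{prop:QI} below, a torsion-free group $\Delta$ that satisfies (Q), and satisfies (T) for some limit pair of $\Lambda$, has a partner in $\Lambda$. The next two lemmas are standard.

\begin{lemma}\label{lem:pairs}
Let $\Lambda<G$ be a lattice. If $x_+^{-1}x_-\in Pn_0P$, then $(x_+,x_-)$ is a limit pair of $\Lambda$ and $\varphi_1(x_+,x_-)\varphi_1(x_-,x_+)\neq0$. In particular, the limit pairs of $\Lambda$ are Zariski-dense in $\bG\times\bG$.
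\end{lemma}

\begin{proof}
Both assertions depend only on the cosets $x_\pm P$, so we may assume that $x_+=x$ and $x_-=xn_0$. The nonvanishing is then clear. Let $s=\nu(\varpi)$ with $\nu\in Y$ strictly dominant, so that $[s^j]\to[v\otimes\bar f]$ and $[s^{-j}]\to[\bar v\otimes f]$. Poincar\'e recurrence for $xsx^{-1}$ acting on $G/\Lambda$ gives $i_j\to\infty$ and $h_j,h_j'\to1$ such that $g_j=h_jxs^{i_j}x^{-1}h_j'\in\Lambda$. This sequence has the required limits.
\end{proof}

\begin{lemma}\label{lem:abelian}
Suppose $k$ is nonarchimedean and $\Delta'<G$ is a discrete copy of $\Z^m$. For a suitable choice of $\bS$, there are a finite-index subgroup $\Delta_0<\Delta'$, an injective homomorphism $\lambda:\Delta_0\to Y$, and a homomorphism $c:\Delta_0\to G$ with relatively compact image, such that
\[
\gamma=\lambda_\gamma(\varpi)\,c_\gamma\qquad(\gamma\in\Delta_0).
\]
Moreover, $\Delta'$ and $c(\Delta_0)$ centralize every cocharacter $\lambda_\gamma$.
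\end{lemma}

\begin{proof}
In characteristic $p$, the $p^j$-th powers of the elements of $\Delta'$ are semisimple for $j$ large, so a finite-index subgroup of $\Delta'$ is Zariski-dense in a $k$-torus $\bT$. In characteristic zero, a finite-index subgroup is Zariski-dense in the direct product of a $k$-torus $\bT$ and a vector group. Its projection to the vector group is finitely generated, hence relatively compact. In both cases the Zariski closure of $\Delta'$ is commutative and contains $\bT$.

Choose $\bS$ to contain the maximal split subtorus $\bT_s$ of $\bT$. The product of $\{\nu(\varpi):\nu\in X_*(\bT_s)\}$ with the maximal compact subgroup of $\bT(k)$ is direct and has finite index in $\bT(k)$. This yields $\Delta_0$, $\lambda$, and $c$. The kernel of $\lambda$ is discrete, relatively compact, and torsion-free, hence trivial.
\end{proof}

The following lemma is the reason for working with $\theta$.

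\begin{lemma}\label{lem:root}
Let $\nu\in Y$ be nonzero, let $\bL$ be its centralizer in $\bG$, and let $c\in\bL(k)$. Then $\varphi_{E_\nu c}(x,x)\neq0$ for some $x\in G$.
\end{lemma}

\begin{proof}
The conclusion is unchanged if $E_\nu c$ is conjugated by an element of $G$. Conjugating by $N$, we may assume that $\nu$ is dominant. Every simple root occurs in $\theta$ with positive coefficient, so $\langle\theta,\nu\rangle>0$. The operator $E=E_\nu$ commutes with $\bL$, and satisfies $Ev=v$ and $\bar f\circ E=\bar f$.

The regular function $h\mapsto\bar f(hcv)$ on $\bL$ is nonzero at $c^{-1}$. It is therefore nonzero at a point $h=h_1h_2$ of the big cell, with $h_1\in P^-\cap\bL(k)$ and $h_2\in U\cap\bL(k)$. Since $h_1$ preserves $k\bar f$ and $h_2$ fixes $v$, we get $\bar f(h_2ch_2^{-1}v)\neq0$. After conjugating by $h_2$, we may thus assume that
\begin{equation}\label{eq:c}
\bar f(cv)\neq0 .
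\end{equation}

Let $u\neq1$ be a $k$-point of the root group of $\theta$. By the Bruhat decomposition of the Levi subgroup of semisimple $k$-rank one attached to $\theta$, we have $u\in P^-nP^-$, where $n\in N$ represents the reflection in $\theta$. As $n\bar v\in k^\times v$, the number $\kappa=\bar f(u\bar v)$ is nonzero. Now $u-1$ maps each weight space $V_\chi$ into $\bigoplus_{j\geq1}V_{\chi+j\theta}$. In particular, the weights occurring in $u\bar v$ are multiples of $\theta$. Since $\langle\theta,\nu\rangle>0$, it follows that
\begin{equation}\label{eq:u}
Eu\bar v=\kappa v\qquad\text{and}\qquad u^{-1}E=E .
\end{equation}
For $x=un_0$, the number $\varphi_{Ec}(x,x)$ is a nonzero multiple of
\[
\bar f(u^{-1}Ecu\bar v)=\bar f(cEu\bar v)=\kappa\,\bar f(cv)\neq0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:virtual}
Let $k$ be any local field, and let $\Lambda<G$ be a subgroup whose limit pairs are Zariski-dense in $\bG\times\bG$. Let $\Delta_0<G$ be a copy of $\Z^m$ whose elements are written as $\gamma=\lambda_\gamma(\varpi)c_\gamma$, where $\lambda:\Delta_0\to Y$ is an injective homomorphism. Suppose that each neighborhood of $1$ in $G$ contains $c_\gamma$ for all $\gamma$ in some finite-index subgroup of $\Delta_0$. Then some finite-index subgroup of $\Delta_0$ satisfies \textup{(Q)} and has a partner in $\Lambda$.
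\end{proposition}

\begin{proof}
Let $\mathcal E$ be the finite set $\{E_\nu:\nu\neq0\}$. For $E\in\mathcal E$, the regular function
\[
(x,y)\mapsto\varphi_E(x,x)\varphi_E(x,y)\varphi_E(y,x)\varphi_E(y,y)
\]
is nonzero at a point of the diagonal, by Lemma~\ref{lem:root}. The function $\varphi_1(x,y)\varphi_1(y,x)$ is nonzero at $(1,n_0)$. As $\bG\times\bG$ is irreducible, there is a limit pair $(x_+,x_-)$ of $\Lambda$ at which none of these functions vanishes. Choose $\varepsilon>0$ and a neighborhood $\mathcal U$ of $\mathcal E$ in $\End(V)$ such that
\[
\|A\|\geq\tfrac12\quad\text{and}\quad|\varphi_A(x,y)|\geq\varepsilon\|A\|\qquad(A\in\mathcal U,\ x,y\in\{x_+,x_-\}).
\]
If $R$ is a positive integer and $\nu\in RY$, then
\[
\|\varpi^{-M(\nu)}\nu(\varpi)-E_\nu\|\leq|\varpi|^{-R}.
\]
Let $\Delta<\Delta_0$ be a finite-index subgroup on which $\lambda_\gamma\in RY$ and $c_\gamma$ is close to $1$. If $R$ is large enough and the $c_\gamma$ are close enough to $1$, then $\varpi^{-M(\lambda_\gamma)}\gamma\in\mathcal U$ for every nontrivial $\gamma\in\Delta$. This gives (T). It also gives $\|\gamma\|\geq\frac12|\varpi|^{M(\lambda_\gamma)}$, which implies (Q) because $M$ is a norm and $\lambda$ is injective. Now apply Proposition~\ref{prop:QI}.
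\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
Take $\Delta_0$, $\lambda$, and $c$ from Lemma~\ref{lem:abelian}. The compact open subgroups of $G$ form a neighborhood basis at $1$. Since $c(\Delta_0)$ is relatively compact, the preimage under $c$ of each of them has finite index in $\Delta_0$. The result follows from Lemma~\ref{lem:pairs} and Proposition~\ref{prop:virtual}.
\end{proof}

\begin{remark}
When $m=r$, Theorem~\ref{thm:main}(i) holds for every Zariski-dense subgroup $\Lambda<G$, discrete or not, provided that $\Delta'<\Lambda$ is discrete. In this case $\lambda(\Delta_0)$ has finite index in $Y$. Hence $c(\Delta_0)$ centralizes $\bS$, and $\lambda_h$ is strictly dominant for some $h\in\Delta_0$. For $\alpha,\beta\in\Lambda$, the sequence $\alpha h^j\beta^{-1}$ then shows that $(\alpha,\beta n_0)$ is a limit pair of $\Lambda$, and Proposition~\ref{prop:virtual} applies.
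\end{remark}

\section{Quasi-isometric ping-pong}

A finitely generated subgroup of $G$ is \emph{quasi-isometrically embedded} if its orbit maps to the symmetric space or Bruhat--Tits building of $G$ are quasi-isometric embeddings. Given a basepoint $o$, the Cartan decomposition provides $C>0$ with $\log\|h\|\leq C\operatorname{dist}(o,ho)+C$ for all $h\in G$. Any subgroup satisfying (Q) is therefore quasi-isometrically embedded. The next statement is a variant of the folklore proposition in \cite{DKT}; compare also \cite{DGK,Tsouvalas}.

\begin{proposition}\label{prop:QI}
Let $k$ be any local field, and let $\Delta,\Lambda<G$ be subgroups, with $\Delta$ finitely generated and torsion-free. If $\Delta$ satisfies \textup{(Q)}, and satisfies \textup{(T)} for a limit pair $(x_+,x_-)$ of $\Lambda$, then $\Delta$ has a partner in $\Lambda$.
\end{proposition}

\begin{proof}
Let $v_\pm$ and $f_\pm$ be multiples of $v_{x_\pm}$ and $f_{x_\pm}$ of norm one. For signs $\tau,\sigma$ and $\gamma\in\Delta$, call $(\tau,\gamma,\sigma)$ \emph{admissible} if $\gamma\neq1$ or $\tau=\sigma$. By (T), there is $\varepsilon\in(0,1)$ such that $|f_{-\tau}(\gamma v_\sigma)|\geq\varepsilon\|\gamma\|$ for all admissible triples. With $a,b$ as in (Q), we can find $g\in\Lambda$ such that, for both signs $\tau$,
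\[
g^{\tau}=t_\tau(v_\tau\otimes f_{-\tau}+R_\tau),\qquad\|R_\tau\|\leq\varepsilon^2/8,\qquad|t_\tau|\geq2\varepsilon^{-1}e^{a+b}.
\]
Indeed, we may take a late term of the sequence defining the limit pair. The scalars $t_\tau$ tend to infinity along that sequence because $G$ acts on $V$ with determinant one.

Let $B_\tau\subset V$ be the closed ball of radius $\varepsilon/2$ about $v_\tau$. If $(\tau,\gamma,\sigma)$ is admissible and $z\in B_\sigma$, then
\[
|f_{-\tau}(\gamma z)|\geq\tfrac{\varepsilon}{2}\|\gamma\|\qquad\text{and}\qquad\|R_\tau\gamma z\|\leq\tfrac{\varepsilon^2}{4}\|\gamma\|.
\]
Setting $t=t_\tau f_{-\tau}(\gamma z)$, we conclude that
\begin{equation}\label{eq:step}
g^\tau\gamma z\in tB_\tau\qquad\text{and}\qquad|t|\geq e^{a(1+|\gamma|)}.
\end{equation}

An element of $\Delta*\Z$ outside $\Delta$ is represented by a word
\[
w=\gamma_0g^{\tau_1}\gamma_1\cdots g^{\tau_n}\gamma_n\qquad(n\geq1)
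\]
in which $(\tau_i,\gamma_i,\tau_{i+1})$ is admissible for $0<i<n$. Put $\tau_0=\tau_1$ and $\tau_{n+1}=\tau_n$, so that the triples with $i=0$ and $i=n$ are admissible too. Applying \eqref{eq:step} $n+1$ times gives
\[
\|g^{\tau_0}wv_{\tau_{n+1}}\|\geq\tfrac12\exp\Big(a\sum_{i=0}^n(1+|\gamma_i|)\Big)\geq\tfrac12e^{a|w|},
\]
where $|w|$ is the word length in $\Delta*\Z$. Together with (Q) for $\Delta$, this shows that $\log\|w\|-a|w|$ is bounded below on $\Delta*\Z$. The map $\Delta*\Z\to G$ thus has finite, hence trivial, kernel, and its image satisfies (Q).
\end{proof}

\section{Keeping the whole abelian subgroup}

In this section $k$ is nonarchimedean, with ring of integers $\mathcal O$. We normalize the absolute value so that $|\varpi|$ is the order $q$ of the residue field. A subset of $\mathcal O$ of diameter at most $\eta$ then has Haar measure at most $\eta$, and $|p|=p^{-d}$ in characteristic zero. Call a subset of a finite-dimensional normed $k$-vector space \emph{$s$-small} if it can be covered by $O(\eta^{-s})$ sets of diameter at most $\eta$ as $\eta\to0$. This property passes to closures and to images under linear maps. We give polynomials the sup norm of their coefficients.

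\begin{lemma}\label{lem:roots}
Let $\mathcal P\subset k[t]$ be an $s$-small set of nonzero polynomials of degree at most $D$. Assume that $s<1$ if $\operatorname{char}k=0$, and that $s<1/D$ otherwise. Then the roots in $\mathcal O$ of the members of $\mathcal P$ form a null set.
\end{lemma}

\begin{proof}
For a polynomial $R$, write $R(t+z)=\sum_iR_i(t)z^i$. Given an $s$-small set $\mathcal R$ of polynomials of degree at most $D$, an integer $\mu\geq1$, and $\delta>0$, put
\[
Z(\mathcal R,\mu,\delta)=\{t\in\mathcal O: R(t)=0\text{ and }|R_\mu(t)|\geq\delta\text{ for some }R\in\mathcal R\}.
\]
We claim that this set is null if $s<1/\mu$. Cover $\mathcal R$ by $O(\eta^{-s})$ subsets of diameter at most $\eta<\delta$, and pick one polynomial from each. If $t\in Z(\mathcal R,\mu,\delta)$, then one of the chosen polynomials $Q$ satisfies $|Q(t)|\leq\eta$ and $|Q_\mu(t)|\geq\delta$. Unless $Q(t)=0$, the ratio $Q_\mu(t)/Q(t)$ is the $\mu$-th elementary symmetric function of the numbers $(t-\alpha)^{-1}$, where $\alpha$ runs over the roots of $Q$ in $\bar k$. In either case, $t$ lies within $(\eta/\delta)^{1/\mu}$ of a root of $Q$. Thus $Z(\mathcal R,\mu,\delta)$ has outer measure $O(\eta^{1/\mu-s})$, and the claim follows.

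A root in $\mathcal O$ of multiplicity $\mu$ of a member of $\mathcal P$ lies in $Z(\mathcal P,\mu,1/j)$ for some $j\in\mathbb N$. This settles the case of positive characteristic. In characteristic zero, such a root lies in $Z(\mathcal P^{(\mu-1)},1,1/j)$ for some $j$, where $\mathcal P^{(\mu-1)}$ is the $s$-small set of $(\mu-1)$-th derivatives of members of $\mathcal P$.
\end{proof}

\begin{lemma}\label{lem:single}
If $\Delta'<G$ is a discrete copy of $\Z^m$ and $\gamma\in\Delta'$ is nontrivial, then $\varphi_\gamma(x,x)\neq0$ for some $x\in G$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:abelian}, a positive power of $\gamma$ equals $\nu(\varpi)c'$, where $\nu\in Y$ is nonzero, both $\gamma$ and $c'$ centralize $\nu$, and $\langle c'\rangle$ is relatively compact. As in the proof of Lemma~\ref{lem:root}, we may conjugate so that $\nu$ is dominant and \eqref{eq:c} holds with $c=\gamma$. Let $u$, $\kappa$, and $E$ be as in \eqref{eq:u}. Since $\langle\theta,\nu\rangle>0$, we have $\gamma^{-j}u\gamma^j\to1$ as $j\to+\infty$. As $G$ has arbitrarily small compact open subgroups, the limit
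\[
y=\lim_{j\to\infty}(\gamma^{-j}u\gamma^j)\cdots(\gamma^{-1}u\gamma)\,u
\]
exists. It satisfies $y=\gamma^{-1}y\gamma u$, that is, $y^{-1}\gamma y=\gamma u$. For $x=yn_0$, the number $\varphi_\gamma(x,x)$ is then a nonzero multiple of
\[
\bar f(\gamma u\bar v)=\bar f(\gamma Eu\bar v)=\kappa\,\bar f(\gamma v)\neq0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
Let $\mathcal K$ be the closure of the image of $\Delta'\smallsetminus\{1\}$ in $\mathbb P(\End(V))$. We claim that there is $x\in G$ such that $\varphi_A(x,x)\neq0$ for all $[A]\in\mathcal K$.

Granting this, the compactness of $\mathcal K$ gives $\varepsilon>0$ and a neighborhood $W$ of $x$ such that $|\varphi_A(y,y')|\geq\varepsilon\|A\|$ for all $[A]\in\mathcal K$ and $y,y'\in W$. Since $Pn_0P$ is dense in $G$, we can choose $x_\pm\in W$ with $x_+^{-1}x_-\in Pn_0P$. By Lemma~\ref{lem:pairs}, this is a limit pair of $\Lambda$ for which $\Delta'$ satisfies (T). Condition (Q) holds for a finite-index subgroup of $\Delta'$ by the proof of part~(i), and hence for $\Delta'$. Proposition~\ref{prop:QI} then completes the proof.

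To prove the claim, we first describe $\mathcal K$. Take $\Delta_0,\lambda,c$ as in Lemma~\ref{lem:abelian}. For nonzero $\nu\in\lambda(\Delta_0)$, let $\Omega_\nu$ be the set of weights of $V$ on which $\nu$ is maximal. For $\gamma\in\Delta'$, put
\[
\Sigma_\nu=\{\delta\in\Delta_0:\lambda_\delta\text{ is constant on }\Omega_\nu\},\qquad
\mathcal A_{\nu,\gamma}=\{E_\nu\gamma c':c'\in\overline{c(\Sigma_\nu)}\}.
\]
Consider a convergent sequence $[\gamma_j]$, with the $\gamma_j\in\Delta'$ distinct. Pass to a subsequence lying in one coset of $\Delta_0$, call its first term $\gamma$, and write $\gamma_j=\gamma\delta_j$. We may choose the subsequence so that $c_{\delta_j}$ converges to some $c'$, and so that for all weights $\chi,\chi'$ the integer sequence $\langle\chi-\chi',\lambda_{\delta_j}\rangle$ is either identically zero or tends to $\pm\infty$. Then $\Omega_{\lambda_{\delta_j}}$ is eventually constant, equal to $\Omega_\nu$ say. We have $\delta_j\in\Sigma_\nu$ for large $j$, and $[\lambda_{\delta_j}(\varpi)]\to[E_\nu]$. Hence $[\gamma_j]\to[E_\nu\gamma c']$.

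Thus each point of $\mathcal K$ is represented by a nontrivial element of $\Delta'$ or by an element of one of the countably many sets $\mathcal A_{\nu,\gamma}$. By Lemmas~\ref{lem:root} and~\ref{lem:single}, the function $x\mapsto\varphi_A(x,x)$ is not identically zero for any of these operators $A$.

Next we estimate the size of $\mathcal A_{\nu,\gamma}$. If $\Omega_\nu$ is a single weight, then that weight is Weyl-conjugate to $\ell\theta$, and $E_\nu$ has rank one. All elements of $\mathcal A_{\nu,\gamma}$ are then proportional to $E_\nu$, and we replace $\mathcal A_{\nu,\gamma}$ by $\{E_\nu\}$. Otherwise, let $m'$ be the rank of $\Sigma_\nu$. We have $m'\leq m$, and $m'\leq r-1$ because $\lambda(\Sigma_\nu)$ lies in a hyperplane of $Y\otimes\R$. Our hypothesis therefore gives $m'<d$.

We may assume $\Delta_0$ was chosen so that $\|c_\delta-1\|\leq|p|$ for all $\delta\in\Delta_0$ in characteristic zero, and $\|c_\delta-1\|\leq q^{-1}$ in characteristic $p$. By the binomial theorem, the image under $c$ of a coset of $\{\delta^{p^j}:\delta\in\Sigma_\nu\}$ has diameter at most $p^{-dj}$ in the first case, and at most $q^{-p^j}$ in the second. There are $p^{jm'}$ such cosets in $\Sigma_\nu$. So $\mathcal A_{\nu,\gamma}$ is $(m'/d)$-small in characteristic zero, and is $s$-small for every $s>0$ in characteristic $p$.

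Finally, we reduce to one variable. Replacing $x$ by another element of $xP$ multiplies $\varphi_A(x,x)$ by a nonzero scalar, and $U^-P$ is Zariski-dense. Hence, for each operator $A$ above, $x\mapsto\varphi_A(x,x)$ is nonzero on $U^-$. Identify $\bU^-$, as a $k$-variety, with an affine space with coordinates $t_1,\dots,t_n$. Our functions become polynomials whose degrees are less than some $D_0$ independent of $A$. The substitution $t_i=t^{D_0^{\,i-1}}$ sends distinct monomials of degree less than $D_0$ to distinct powers of $t$. It therefore defines a curve $t\mapsto x(t)\in U^-$ for which each $\varphi_A(x(t),x(t))$ is a nonzero polynomial in $t$, of bounded degree and depending linearly on $A$. Apply Lemma~\ref{lem:roots} to each of the countably many families. Almost every $t\in\mathcal O$ is a root of none of these polynomials, and $x=x(t)$ is then as claimed.
\end{proof}

\begin{remark}\label{rem:Qp}
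The proof above works for any discrete copy $\Delta'$ of $\Z^m$ in $G$, whether or not it lies in $\Lambda$. In this generality the claim fails for $\SL_3(\Q_p)$. Let $p$ be odd, let $\zeta$ be a topological generator of $\Z_p^\times$, and let $\Delta'$ be generated by $\operatorname{diag}(\zeta p^{-1},p^{-1},\zeta^{-1}p^2)$ and $\operatorname{diag}(p,1,p^{-1})$. In the projectivized space of $3\times3$ matrices, $\Delta'$ accumulates at every point $[\operatorname{diag}(s,t,0)]$, and each linear form vanishes at one of these points. Here $V=\mathfrak{sl}_3$, and $\varphi_\gamma(x,x)$ is a constant times the product of the $(3,1)$ entries of $x^{-1}\gamma x$ and $x^{-1}\gamma^{-1}x$. It follows that $\Delta'$ satisfies (T) for no pair. This shows a limit of the method, but does not show that $\Delta'$ has no partner.
\end{remark}

\section{Archimedean lattices}

For archimedean $k$, the hypothesis of Proposition~\ref{prop:virtual} is a real restriction on $\Delta_0$. We meet it by finding a torus that is a power of the norm-one torus of a single quadratic extension. We use Harder's Hasse principle: a projective homogeneous variety of a connected linear algebraic group over a number field has a rational point if it has a point over every completion \cite{Harder,Borovoi}.

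\begin{proof}[Proof of Theorem~\ref{thm:real}]
Let $\Lambda<G$ be a lattice. By Margulis's arithmeticity theorem \cite[Ch.~IX]{Margulis}, we may assume that $\Lambda$ is commensurable with $\bH(\mathcal O_F)$. Here $F$ is a number field with a place $w_0$ such that $F_{w_0}=k$, the group $\bH$ is an $F$-form of $\bG$, and $\bH(F_w)$ is compact for every archimedean $w\neq w_0$. The Dynkin diagram has no symmetries. So $\bH$ is of inner type, and every parabolic subgroup is conjugate to its opposites.

The group $\bH$ is split at all but finitely many places \cite[Thm.~6.7]{PlatonovRapinchuk}. At any finite place $w$, it splits over every quadratic extension of $F_w$. Indeed, the center of its simply connected cover is trivial or $\mu_2$, and a quadratic extension of $F_w$ kills $H^2(F_w,\mu_2)$. Moreover, $H^1$ of a simply connected semisimple group over a $p$-adic field is trivial \cite[Thm.~6.4]{PlatonovRapinchuk}. By weak approximation, choose a quadratic extension $K/F$ in which $w_0$ splits, but in which no other archimedean place splits, nor any finite place where $\bH$ is nonsplit. Then $\bH$ is split over every completion of $K$ not lying above $w_0$. Let $\sigma$ be the nontrivial automorphism of $K/F$, and embed $K$ in $k$ by a place above $w_0$.

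Let $\mathbf X$ be the $F$-variety of parabolic subgroups of $\bH$ having the type of a minimal parabolic $k$-subgroup of $\bG$. It has points over all completions of $K$, hence a $K$-point. It therefore contains a big cell defined over $K$, so the $F$-points of the Weil restriction $R_{K/F}\mathbf X$ are Zariski-dense. Opposite pairs form a nonempty open subset of $\mathbf X\times\mathbf X$, so some $\bP\in\mathbf X(K)$ is opposite to $\sigma(\bP)$. The Levi subgroup $\bP\cap\sigma(\bP)$ is defined over $F$, and so is its connected center $\bS$. Since $\bH$ is of inner type, $\bS$ is split over $K$. Over $k$, it is thus a maximal split torus of $\bG$.

We check that $\sigma$ acts on $Y=X_*(\bS)$ by $-1$. The $r$ maximal proper parabolic subgroups containing $\bP$ are attached to cocharacters $\nu_1,\dots,\nu_r$ forming a basis of $Y\otimes\Q$. The parabolic subgroups attached to $\sigma(\nu_i)$ and to $-\nu_i$ have the same type and both contain $\sigma(\bP)$, so they coincide. Hence $\sigma(\nu_i)$ is a positive multiple of $-\nu_i$, and equals $-\nu_i$ because $\sigma^2=1$.

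Exactly one archimedean place of $F$ splits in $K$. By Dirichlet's unit theorem, there is $\varpi\in\mathcal O_K^\times$ of infinite order with $\sigma(\varpi)=\varpi^{-1}$. This unit has absolute value one at the archimedean places not above $w_0$. By Kronecker's theorem, after possibly inverting $\varpi$, we have $|\varpi|>1$ in $k$. For $\nu\in Y$,
\[
\sigma(\nu(\varpi))=(-\nu)(\varpi^{-1})=\nu(\varpi),
\]
so $\{\nu(\varpi):\nu\in Y\}$ is a copy of $\Z^r$ in $\bH(F)$. In a faithful $F$-representation of $\bH$, each $\nu(\varpi)$ is a linear combination of the weight projections of $\bS$ with coefficients in $\mathcal O_K$. This group therefore has bounded denominators, so a finite-index subgroup $\Delta_0$ of it lies in $\bH(\mathcal O_F)\cap\Lambda$. By Lemma~\ref{lem:pairs} and Proposition~\ref{prop:virtual}, applied with $c_\gamma=1$, a finite-index subgroup of $\Delta_0$ has a partner in $\Lambda$.
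\end{proof}

\end{document}
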